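\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newcommand{\R}{{\bf R}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\Q}{{\bf Q}}
\newcommand{\N}{{\bf N}}
\newcommand{\F}{{\bf F}}
\newcommand{\CP}{{\bf CP}}
\newcommand{\Lm}{\Lambda}
\newcommand{\lm}{\lambda}
\newcommand{\ga}{\gamma}
\newcommand{\hb}{\hfill$\Box$\medskip}
\newcommand{\st}[1]{\medskip\noindent{\bf #1}}
\newcommand{\step}[1]{\smallskip\noindent{\it #1}}

\title{Iteration theory of twisted loop space cohomology\\ and growth of closed geodesics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove an iteration inequality, a dihedral trace formula and a common gap theorem for the cohomology of sublevel sets of the energy, with coefficients in a sign local system. We apply them to closed Riemannian manifolds $M$ with $\chi(M)\ne0$ which admit a nontrivial $\pi_1$-invariant homomorphism $\pi_2(M)\to\{\pm1\}$. For every metric on such a manifold, the reciprocals of the lengths of the geometrically distinct contractible closed geodesics have a divergent sum. The same conclusion is obtained for every closed manifold with finite fundamental group, unless the rational cohomology of its universal cover is generated by one class of degree at least $3$. In particular, for every metric on $\CP^m$ and every $\varepsilon>0$, there are more than $L/(\log L)^{1+\varepsilon}$ closed geodesics of length at most $L$ for arbitrarily large $L$. No nondegeneracy or curvature condition is imposed.
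\end{abstract}

\section{Introduction}

This paper has two parts. The first describes how the twisted cohomology of a sublevel set of the energy behaves under iteration and reversal of loops. The second uses this description to estimate from below the growth of the number of closed geodesics of an arbitrary Riemannian metric.

\subsection{Main results for the closed geodesic problem}

Let $(M,g)$ be a smooth closed connected Riemannian manifold of dimension $n\ge2$. Closed geodesics are always nonconstant, and two of them are {\it geometrically distinct} if their images differ.

\st{Definition 1.1.} {\it Let $\mathcal C(M,g)$ be the set of images of contractible closed geodesics. For $\Gamma\in\mathcal C(M,g)$ let $\lm(\Gamma)$ be the least length of a contractible closed geodesic with image $\Gamma$. We put
$$N(L)={}^\#\{\Gamma\in\mathcal C(M,g)\mid \lm(\Gamma)\le L\},\qquad
\mathcal Z(M,g)=\sum_{\Gamma\in\mathcal C(M,g)}\frac1{\lm(\Gamma)}\in[0,+\infty].$$}

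\noindent{\bf Remark 1.1.} If $M$ is simply connected, $N(L)$ is the usual counting function of prime closed geodesics. The equality $\mathcal Z(M,g)=+\infty$ is the analogue of Euler's theorem that $\sum1/p$ diverges over the primes.
\medskip

In \cite{GM2} of 1969, D. Gromoll and W. Meyer used the iteration formulas of R. Bott \cite{Bott} to find infinitely many closed geodesics on simply connected manifolds whose free loop space has unbounded Betti numbers. In \cite{VS} of 1976, M. Vigu\'e-Poirrier and D. Sullivan showed that this applies whenever $H^*(M;\Q)$ needs at least two generators. M. Gromov in \cite{Gro} of 1978, and W. Ballmann and W. Ziller in \cite{BZ} of 1982, bounded $N(L)$ from below in terms of these Betti numbers. Their estimates require all closed geodesics to be nondegenerate.

Much less is known about growth for arbitrary metrics. In \cite{BH} of 1984, V. Bangert and N. Hingston proved that the closed geodesics on a manifold with $\pi_1=\Z$ grow at least like the primes. For $S^2$, infinitude is due to J. Franks \cite{Fra} and Bangert \cite{Ban}, growth like the primes to Hingston \cite{Hin} in 1993, and quadratic growth to B. Albach \cite{Alb}. In 2026 the preprint \cite{OAI} obtained infinitely many closed geodesics on every Riemannian sphere, and Z. Chen, S. Deng and H. Zhang \cite{CDZ} treated the simply connected compact rank one symmetric spaces. These two theorems assert that $N(L)\to+\infty$. To our knowledge, no rate of growth valid for all metrics has been known on $\CP^m$ for any $m\ge2$.

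We consider the following conditions.

\smallskip
(H1) There is a nontrivial $\pi_1(M)$-invariant homomorphism $\rho:\pi_2(M)\to\{\pm1\}$.

(H2) The Euler characteristic $\chi(M)$ is not zero.
\smallskip

\noindent Condition (H1) holds if some class in $H^2(M;\Z_2)$ is nonzero on a $2$-sphere. Our results on closed geodesics are as follows.

\st{Theorem 1.1.} {\it If $M$ satisfies (H1) and (H2), then $\mathcal Z(M,g)=+\infty$ for every Riemannian metric $g$.}

\st{Theorem 1.2.} {\it If $M$ is simply connected and the algebra $H^*(M;\Q)$ is not generated by one element, then $\mathcal Z(M,g)=+\infty$ for every Riemannian metric $g$.}

\st{Corollary 1.1.} {\it Suppose that $\pi_1(M)$ is finite and that the rational cohomology of the universal cover is not generated by one class of degree at least $3$. Then $\mathcal Z(M,g)=+\infty$ for every $g$. This includes every simply connected $M$ with $b_2(M)\neq0$.}

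\st{Corollary 1.2.} {\it Under the hypotheses of Theorem 1.1 or of Corollary 1.1, for every $g$ and every $\varepsilon>0$ we have
$$\limsup_{L\to+\infty}\ N(L)\,\frac{(\log L)^{1+\varepsilon}}{L}=+\infty .$$}

Typical examples are $\CP^m$ and all simply connected K\"ahler manifolds. Theorem 1.1 puts no restriction on $\pi_1(M)$. It applies to $X\times S^2$ for any closed $X$ with $\chi(X)\ne0$, and to $X^{2m}\#\CP^m$, $m\ge2$, whenever $\chi(X)\ne1-m$. When $\pi_1(X)$ is infinite, we do not know an earlier general proof even that every metric on these manifolds has infinitely many contractible closed geodesics.

\st{Remark 1.2.} (i) Infinitude on $\CP^m$ is contained in \cite{CDZ}; what we add there is the rate. On $S^2$ our estimate is weaker than those of \cite{Hin,Alb}.

(ii) Reversibility of the metric is essential. Katok's Finsler metrics on $\CP^m$ have only finitely many closed geodesics, see \cite{Zil}.

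(iii) We obtain no lower bound for $N(L)$ at every large $L$. Our proof also does not cover $S^n$ for $n\ge3$, the quaternionic projective spaces or the Cayley plane, which violate (H1). So the following remains open.

\st{Conjecture 1.1.} {\it $\mathcal Z(M,g)=+\infty$ whenever $\pi_1(M)$ is finite.}

\subsection{Iteration formulas for twisted cohomology of sublevel sets}

Our use of the reflection has a precedent in the work \cite{LZ} of C. Liu and D. Zhang on brake orbits. The iterates of a reversible orbit have dihedral symmetry. They showed that the part of the second variation which is even under the reflection obeys its own Bott-type formula, and they then brought all orbits simultaneously into one window by a common index jump. Like them we split into even and odd parts, in our case for the cohomology of a whole sublevel set. The resulting formulas are different from theirs and are proved here directly.

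Let $\Lm$ be the Hilbert manifold of contractible $H^1$ loops $\R/\Z\to M$, and put
$$E(\ga)=\int_0^1|\dot\ga|^2ds,\qquad \Lm^t=\{E\le t^2\},\qquad (\tau\ga)(s)=\ga(-s).$$
We call $t>0$ {\it regular} if it is not the length of a contractible closed geodesic. If $t$ is regular, so is $t/k$ for each $k\in\N$. The rotations $S^1$ and the reflection $\tau$ generate an action of $O(2)$ on $\Lm$.

Assume (H1) and let $p$ be an odd prime. In Section 3 we obtain from $\rho$ an $O(2)$-equivariant local system $\F_\rho$ of one-dimensional $\F_p$-vector spaces on $\Lm$. We write
$$V(t)=H^*(\Lm^t;\F_\rho),\qquad A(t)=H^*_{\Z_p}(\Lm^t;\F_\rho).$$
Both depend on $p$, and $\tau$ acts on both. The space $A(t)$ is a module over $H^*(B\Z_p;\F_p)$, whose generator of degree two we denote by $u$. If $W$ is a graded $\F_p$-vector space with an involution, let $W^{d,\pm}$ be the even and odd parts in degree $d$, and define the {\it graded trace}
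$$T_W(q)=\sum_d(\dim W^{d,+}-\dim W^{d,-})\,q^d\in\Z[[q]].$$

\noindent{\bf Theorem 1.3.} {\it Assume (H1). For every odd prime $p$ and every regular $t$,
\begin{equation}\label{smith}
\dim V(t/p)\le\dim V(t).
\end{equation}
If equality holds, then the natural map $A(t)\to V(t)$ is onto, $u$ acts injectively on $A(t)$, and
\begin{equation}\label{trace}
\dim A^d(t)=\sum_{j\le d}\dim V^j(t),\qquad T_{A(t)}(q)=\frac{1-q}{1+q^2}\,T_{V(t)}(q).
\end{equation}}

The next result plays the role of the common index jump theorem. It allows infinitely many closed geodesics.

\st{Theorem 1.4.} {\it Assume (H1) and $\mathcal Z(M,g)<+\infty$. There is $B\in\N$ with the following property. For every $G>0$ there are an odd prime $p$ and an open interval $I\subset(0,+\infty)$ of length $G$ such that

(i) no contractible closed geodesic with length in $I$ is fixed by $\Z_p$;

(ii) $\dim V(t/p)=\dim V(t)\le B$ for every regular $t\in I$.}

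\st{Remark 1.3.} Inequality (\ref{smith}) and its equality case are an application of the classical Smith--Borel theory, see \cite{Bre}. Its use in filtered Floer homology is due to E. Shelukhin \cite{She}. The idea of combining it with an upper bound, so that the dimension becomes constant on long intervals, comes from E. \c Cineli, V. Ginzburg and B. G\"urel \cite{CGG}. The vanishing of loop homology with such local coefficients is due to A. Ritter \cite{Rit} and to P. Albers, U. Frauenfelder and A. Oancea \cite{AFO}. That vanishing is uniform in the action is known for symplectic homology, see \cite{GS}. We give a direct proof of the version needed here.

\subsection{Sketch of the proofs of Theorems 1.1 and 1.2}

Suppose that $\mathcal Z(M,g)<+\infty$. The proof of Theorem 1.1 has three steps.

\step{Step 1.} The restriction $V(t+C)\to V(t)$ is zero for a constant $C$. So $\dim V(t)$ is controlled by the closed geodesics with length in $[t,t+C]$. Because $\mathcal Z(M,g)$ is finite, many such windows contain only iterates of a fixed finite family. With (\ref{smith}), this bounds $\dim V(t)$ for all $t$ and leads to Theorem 1.4.

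\step{Step 2.} The reflection exchanges each closed geodesic with its reverse, so each critical level has even and odd parts of equal size. By (\ref{trace}), $T_{V(t)}$ is then constant on the interval $I$ of Theorem 1.4. The constant loops give $T_{V(t)}(-1)=\chi(M)\neq0$. Hence there is one degree $d$ with $V^d(t)\ne0$ throughout $I$.

\step{Step 3.} Along $I$, the dimension of $A^d(t)$ drops each time $t$ increases by $C$. It is at most $B$, so $I$ cannot be arbitrarily long.
\smallskip

Theorem 1.2 is simpler. We apply the same sparseness to degrees in place of lengths, and compare with the Betti numbers of the loop space.

Section 2 recalls the Morse theory that we use. Section 3 studies $V(t)$. Theorems 1.3 and 1.4 are proved in Section 4, Theorem 1.1 in Section 5, and Theorem 1.2 and the corollaries in Section 6.

\section{Variational set up}

The functional $E$ is $O(2)$-invariant and satisfies the Palais--Smale condition. Its nonconstant critical points on $\Lm$ are the contractible closed geodesics. Let $D_p\subset O(2)$ be generated by $\Z_p$ and $\tau$.

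\st{Lemma 2.1.} {\it If $t$ is regular, $\Lm^t$ has the $D_p$-homotopy type of a compact smooth $D_p$-manifold with boundary.}

\st{Proof.} Choose a multiple $k$ of $p$ such that $t/\sqrt k$ is less than the injectivity radius. The geodesic polygons in $\Lm^t$ with vertices at the times $j/k$ form a compact manifold with boundary, as in \S16 of \cite{Mil}, and $D_p$ acts smoothly on it. On each interval $[j/k,(j+1)/k]$, replace the central part of relative length $r\in[0,1]$ by the minimizing geodesic with the same ends. This does not increase $E$, and it is a $D_p$-equivariant deformation retraction onto the polygons. \hb

Suppose now that $\mathcal Z(M,g)<+\infty$. Then $N(L)$ is finite for every $L$, and $\mathcal C(M,g)=\{\Gamma_1,\Gamma_2,\dots\}$ is finite or countable. Put $\lm_j=\lm(\Gamma_j)$ and choose a contractible closed geodesic $c_j$ with image $\Gamma_j$ and length $\lm_j$. It is the $o_j$-fold iterate of a prime closed geodesic, for some $o_j\in\N$.

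The nonconstant critical set consists of the isolated circles $S^1\cdot c_j^m$ and $S^1\cdot\tau c_j^m$, $m\in\N$. These two circles are always different, since $c(-s)=c(s+a)$ for all $s$ would give $\dot c(a/2)=0$.

For a critical circle $K$ of length $\ell$, its local cohomology is
$$C^*(K)=H^*(\{E<\ell^2\}\cup K,\{E<\ell^2\}).$$
If $t<t'$ are regular and $\ell$ is the only critical length between them, the deformation lemma and excision give
\begin{equation}\label{level}
H^*(\Lm^{t'},\Lm^t)\cong\bigoplus_KC^*(K),
\end{equation}
where $K$ runs over the critical circles of length $\ell$; see \cite{GM2} and Chapter I of \cite{Cha}. This isomorphism is induced by inclusions of $O(2)$-invariant pairs. It therefore holds with local coefficients and in $\Z_p$-equivariant cohomology, and $\tau$ maps the summand of $K$ onto that of $\tau K$.

\st{Proposition 2.1.} (Bott \cite{Bott}, Gromoll--Meyer \cite{GM1,GM2}) {\it For each $j$ there are $\alpha_j\ge0$ and $\beta_j\in\N$ such that, for all $m\in\N$ and every local system of rank one over any field,

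(i) $\dim C^*(S^1\cdot c_j^m)\le\beta_j$;

(ii) $C^d(S^1\cdot c_j^m)=0$ unless $|d-m\alpha_j|\le4n$.

\noindent The same holds for the reversed circles.}
\medskip

We recall why the constants do not depend on the coefficients. Bott's formulas give $|{\rm ind}(c_j^m)-m\alpha_j|\le2n$. They also divide the iterates into finitely many families, each consisting of iterates of one $c_j^{m_i}$ with the same nullity as $c_j^{m_i}$. By \cite{GM1,GM2}, the integral local homology in a slice transverse to the circle is the same throughout a family, after a shift by the index. It is finitely generated, and after this shift it lies in degrees $0,\dots,2n-2$. A neighborhood of the circle fibers over the circle with the slice as fiber, and the local system is trivial on the slice. The Wang sequence now gives (i) and (ii).

\section{Twisted cohomology of sublevel sets}

In this section we assume (H1). The evaluation $\ga\mapsto\ga(0)$ is a fibration $\Lm\to M$, and the constant loops form a section. Hence $\pi_1(\Lm)=\pi_2(M)\rtimes\pi_1(M)$. Since $\rho$ is invariant, it extends to a homomorphism $\pi_1(\Lm)\to\{\pm1\}$ which is trivial on $\pi_1(M)$. Let $\hat\Lm\to\Lm$ be the corresponding double cover, with deck transformation $\kappa$. It is trivial over the constant loops $M$.

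The group $O(2)$ fixes the constant loops. Rotations act trivially on $\pi_1(\Lm)$, while $\tau$ inverts $\pi_2(M)$ and fixes $\pi_1(M)$. So $\rho$ is preserved, and the action lifts to an action on $\hat\Lm$ that commutes with $\kappa$ and is trivial on both sheets over $M$.

For an odd prime $p$, cohomology with coefficients in $\F_\rho$ means the $(-1)$-eigenspace of $\kappa$ in the $\F_p$-cohomology of the preimage in $\hat\Lm$. Equivariant cohomology is defined in the same way.

\st{Proposition 3.1.} {\it There is $C>0$, independent of the odd prime $p$, such that the restriction $V(t')\to V(t)$ is zero whenever $t>0$ and $t'\ge t+C$.}

\st{Proof.} Cover $M$ by open sets $W_1,\dots,W_r$, each contained in a closed coordinate ball. Since the ball is contractible, there is a smooth family of loops $\sigma_{x,\theta}$ based at $x$, where $x$ lies in the ball and $\theta\in\R/\Z$, with two properties: $\sigma_{x,0}$ is constant, and $\rho=-1$ on the class of $\theta\mapsto\sigma_{x,\theta}$. Choose $c>0$ with $E(\sigma_{x,\theta})\le c^2$ for all these families. For open $W\subset M$ put $\Lm_W^t=\{\ga\in\Lm^t\mid\ga(0)\in W\}$.

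\step{Step 1. If $W\subset W_i$ for some $i$, then $H^*(\Lm_W^{t+c};\F_\rho)\to H^*(\Lm^t_W;\F_\rho)$ is zero.}

Put $s_0=c/(t+c)$. Let $h_\theta(\ga)$ be the loop which runs through $\sigma_{\ga(0),\theta}$ on $[0,s_0]$ and through $\ga$ on $[s_0,1]$. For $\ga\in\Lm^t_W$,
$$E(h_\theta(\ga))\le \frac{c^2}{s_0}+\frac{t^2}{1-s_0}=(t+c)^2 .$$
So $h_\theta$ maps $\Lm_W^t$ to $\Lm^{t+c}_W$. Shrinking $s_0$ to $0$ shows that $h_0$ is homotopic to the inclusion. Let $\hat h_0$ be the corresponding lift to $\hat\Lm$.

Since $\ga$ is contractible, $\rho=-1$ on the closed path $\theta\mapsto h_\theta(\ga)$. The family $h_\theta$ therefore lifts to a homotopy from $\hat h_0$ to $\kappa\hat h_0$. On the $(-1)$-eigenspace of $\kappa$ this gives $\hat h_0^*=-\hat h_0^*$. As $p$ is odd, $\hat h_0^*=0$.

\step{Step 2. For $U_i=W_1\cup\dots\cup W_i$, the map $H^*(\Lm_{U_i}^{t+ic};\F_\rho)\to H^*(\Lm^t_{U_i};\F_\rho)$ is zero for all $t>0$.}

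The case $i=1$ is Step 1. Assume the claim for $i$, and let $a$ be a class on $\Lm_{U_{i+1}}^{t+(i+1)c}$. It restricts to zero on both $\Lm^{t+c}_{U_i}$ and $\Lm^{t+c}_{W_{i+1}}$. By the Mayer--Vietoris sequence, its restriction to $\Lm^{t+c}_{U_{i+1}}$ is the coboundary of a class $b$ on $\Lm^{t+c}_{U_i\cap W_{i+1}}$. By Step 1, $b$ vanishes at level $t$. Hence so does $a$.

The proposition follows with $C=rc$. \hb

\noindent{\bf Proposition 3.2.} {\it For every odd prime $p$ and every regular $t$, we have $T_{V(t)}(-1)=\chi(M)$.}

\st{Proof.} Let $\hat\Lm^t$ be the preimage of $\Lm^t$. By Lemma 2.1 it is equivalent to a finite complex on which the group $\{1,\tau,\kappa,\tau\kappa\}$ acts. As $p$ is odd, the Euler characteristic of each isotypic component can be computed on cochains, and is the same over $\F_p$ as over $\Q$. The Lefschetz number of an involution is the Euler characteristic of its fixed set. Hence
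\begin{equation}\label{lef}
T_{V(t)}(-1)=\tfrac12\Big(\chi\big((\hat\Lm^t)^\tau\big)-\chi\big((\hat\Lm^t)^{\tau\kappa}\big)\Big).
\end{equation}

A loop fixed by $\tau$ runs along a path and back. The homotopy $\ga_r(s)=\ga(r\min\{s,1-s\})$, $r\in[0,1]$, does not increase the energy of such a loop. It retracts $(\Lm^t)^\tau$ onto $M$. So the preimage of $(\Lm^t)^\tau$ has two components, each homotopy equivalent to $M$. On each of them $\tau$ covers the identity and has fixed points, so it is the identity. Thus $\chi((\hat\Lm^t)^\tau)=2\chi(M)$, and $\tau\kappa$ has no fixed point. Now use (\ref{lef}). \hb

\section{Proof of Theorems 1.3 and 1.4}

\noindent{\bf Proof of Theorem 1.3.} Let $F^t$ be the fixed set of $\Z_p$ in $\Lm^t$. The iteration map $\psi(\ga)(s)=\ga(ps)$ is a homeomorphism from $\Lm^{t/p}$ onto a union of components of $F^t$. Any other components consist of iterates of noncontractible loops. The map $\psi$ fixes the constant loops and acts on $\pi_2(M)\subset\pi_1(\Lm)$ as multiplication by $p$. Since $p$ is odd, $\psi^*\F_\rho\cong\F_\rho$. Hence
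\begin{equation}\label{fix}
\dim V(t/p)\le\dim H^*(F^t;\F_\rho).
\end{equation}

The fixed set of $\Z_p$ in $\hat\Lm^t$ is the preimage of $F^t$, again because $p$ is odd. By Lemma 2.1 and the localization theorem (Chapter VII of \cite{Bre}), restriction is an isomorphism
\begin{equation}\label{loc}
A^d(t)\cong H^d_{\Z_p}(F^t;\F_\rho)\qquad\mbox{for all large }d.
\end{equation}
The space $H^*(B\Z_p;\F_p)$ has dimension one in every degree $\ge0$. So for large $d$ the right side of (\ref{loc}) has dimension $\dim H^*(F^t;\F_\rho)$.

The group $\Z_p$ acts trivially on $V(t)$, since it lies in the connected group $S^1$. The spectral sequence of the Borel construction thus has
$$E_2=H^*(B\Z_p;\F_p)\otimes V(t)$$
and converges to $A(t)$. In large total degree $E_2$ has dimension $\dim V(t)$. Together with (\ref{fix}) and (\ref{loc}), this proves (\ref{smith}).

If equality holds in (\ref{smith}), all differentials vanish in large total degree. A first nonzero differential would commute with $u$, which is injective on $E_2$. It would then be nonzero in arbitrarily large degrees. Therefore $E_2=E_\infty$. It follows that $A(t)\to V(t)$ is onto, that $u$ is injective on $A(t)$, and that the first formula in (\ref{trace}) holds.

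Finally, $\tau$ acts on the spectral sequence. It inverts $\Z_p$, so it acts by $-1$ on $H^1(B\Z_p;\F_p)$ and on $u$. The graded trace of $H^*(B\Z_p;\F_p)$ is thus
$$1-q-q^2+q^3+q^4-\cdots=\frac{1-q}{1+q^2}.$$
Graded traces are additive in exact sequences and multiplicative in tensor products, because $p$ is odd. This gives the second formula in (\ref{trace}). \hb

\noindent{\bf Lemma 4.1.} {\it Let $G>0$, and let $(\mu_j)$ be a finite or countable family of positive numbers with $\sum1/\mu_j<1/G$. Let $0<a<b$. For all large $R$, the interval $(Ra,Rb)$ contains an open interval of length $G$ which contains no integer multiple of any $\mu_j$.}

\st{Proof.} For every $J$ we have ${}^\#\{j\mid\mu_j\le x\}\le J+x\sum_{j>J}1/\mu_j$. So this number is $o(x)$ as $x\to+\infty$. The number of multiples in $(Ra,Rb)$ is therefore at most
$$R(b-a)\sum_j\frac1{\mu_j}+{}^\#\{j\mid\mu_j\le Rb\}=R(b-a)\sum_j\frac1{\mu_j}+o(R).$$
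For large $R$ they cut $(Ra,Rb)$ into intervals whose average length exceeds $G$. \hb

\noindent{\bf Proof of Theorem 1.4.} We use the notation of Section 2 and the constant $C$ of Proposition 3.1.

\step{Step 1. A bound for $\dim V(t)$ that is independent of $t$ and $p$.}

Choose $J$ with $\sum_{j>J}1/\lm_j<1/(C+1)$, and an integer
$$B\ge\sum_{j\le J}2\beta_j\Big(\frac{C+1}{\lm_j}+1\Big).$$
Let $p$ be any odd prime and let $t_0$ be regular. Choose an interval $(a,b)\ni t_0$ of regular values with $a>0$. The dimension of $V$ is constant on it.

By Lemma 4.1, for large $k$ the interval $(p^ka,p^kb)$ contains an interval of length $C+1$ which contains no multiple of any $\lm_j$ with $j>J$. Choose regular $t<t'$ in it with $t'\ge t+C$. By Proposition 3.1, $V(t)$ injects into $H^{*+1}(\Lm^{t'},\Lm^t;\F_\rho)$. Only iterates of $c_1,\dots,c_J$ and of their reverses have lengths in $[t,t']$. So (\ref{level}) and Proposition 2.1 give $\dim V(t)\le B$. Applying (\ref{smith}) $k$ times, we get
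$$\dim V(t_0)=\dim V(t/p^k)\le\dim V(t)\le B .$$

\step{Step 2. Choice of $p$ and $I$.}

Given $G$, choose $J'$ with $\sum_{j>J'}1/\lm_j<1/(2G)$. Then choose an odd prime $p$ which divides none of $o_1,\dots,o_{J'}$ and satisfies $p>2G\sum_{j\le J'}1/\lm_j$. Put
$$\mu_j=p\lm_j\quad\mbox{for }j\le J',\qquad \mu_j=\lm_j\quad\mbox{for }j>J'.$$
Then $\sum1/\mu_j<1/G$. The geodesic $c_j^m$ is fixed by $\Z_p$ only if $p$ divides $o_jm$, and in that case its length is a multiple of $\mu_j$.

For this $p$, Step 1 shows that $\dim V$ attains a maximum $B_p\le B$ on the regular values. Let $(a,b)$, $a>0$, be an interval of regular values on which $\dim V=B_p$. By Lemma 4.1, for some $k\ge1$ there is an open interval $I\subset(p^ka,p^kb)$ of length $G$ which contains no multiple of any $\mu_j$. This gives (i). For regular $t\in I$, (\ref{smith}) yields
$$B_p=\dim V(t/p^k)\le\dim V(t/p)\le\dim V(t)\le B_p ,$$
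which gives (ii). \hb

\section{Proof of Theorem 1.1}

Assume (H1), (H2) and $\mathcal Z(M,g)<+\infty$. Let $C$ and $B$ be given by Proposition 3.1 and Theorem 1.4. Apply Theorem 1.4 with $G=(B+2)C$ to obtain $p$ and $I$. By (ii) of that theorem, the equality case of Theorem 1.3 holds at every regular $t\in I$.

\st{Claim 1.} {\it For regular $t<t'$ in $I$, the restriction $A(t')\to A(t)$ is injective.}

\step{Proof of Claim 1.} The gradient flow of $E$ preserves the fixed set of $\Z_p$. By (i) of Theorem 1.4, this set contains no critical point with length in $[t,t']$. So $F^t$ is a deformation retract of $F^{t'}$. By (\ref{loc}), $A(t')\to A(t)$ is an isomorphism in all large degrees. Each element of its kernel is thus killed by a power of $u$. Since $u$ is injective on $A(t')$, the kernel is zero.

\st{Claim 2.} {\it The polynomial $T_{V(t)}$ is the same for all regular $t\in I$.}

\step{Proof of Claim 2.} There are only finitely many critical lengths in $I$. So it suffices to compare regular values $t<t'$ with exactly one critical length between them. By Claim 1 there is a $\tau$-equivariant exact sequence
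$$0\to A^d(t')\to A^d(t)\to H^{d+1}_{\Z_p}(\Lm^{t'},\Lm^t;\F_\rho)\to0$$
for every $d$. By (\ref{level}), the last term is a direct sum over the critical circles at this level. The reflection permutes the summands and preserves none of them. Its even and odd parts on the sum therefore have equal dimension. Hence $T_{A(t')}=T_{A(t)}$, and (\ref{trace}) gives $T_{V(t')}=T_{V(t)}$.

\medskip
By Proposition 3.2 and (H2), the polynomial in Claim 2 is not zero. Choose $d$ such that its coefficient of $q^d$ is not zero. Then
\begin{equation}\label{nonzero}
V^d(t)\ne0\qquad\mbox{for every regular }t\in I.
\end{equation}

Let $t$ and $t'\ge t+C$ be regular values in $I$, and consider the commutative diagram
$$\begin{array}{ccc}
A^d(t')&\longrightarrow&A^d(t)\\
\downarrow&&\downarrow\\
V^d(t')&\longrightarrow&V^d(t).
\end{array}$$
The lower arrow is zero by Proposition 3.1. The right arrow is onto by Theorem 1.3, and its target is not zero by (\ref{nonzero}). So the upper arrow is not onto. It is injective by Claim 1. Thus
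\begin{equation}\label{drop}
\dim A^d(t')<\dim A^d(t).
\end{equation}

Since $I$ has length $(B+2)C$, it contains regular values $t_0<t_1<\dots<t_{B+1}$ with $t_{i+1}\ge t_i+C$. By (\ref{trace}) and Theorem 1.4 we have $\dim A^d(t_0)\le B$. Then (\ref{drop}) gives $\dim A^d(t_{B+1})<0$, which is impossible. This proves Theorem 1.1. \hb

\section{Proof of Theorem 1.2}

In the proof of Theorem 1.2, $M$ is simply connected, so $\Lm$ is the whole free loop space. Coefficients are rational and untwisted, and $b_d$ denotes the $d$-th Betti number. We use two known results.

\smallskip
(a) (Gromov \cite{Gro}; see also \cite{BZ}.) There is $c>0$ such that $H_d(\Lm^t)\to H_d(\Lm)$ is onto whenever $d\ge1$ and $t\ge cd$.

\smallskip
(b) (Vigu\'e-Poirrier and Sullivan \cite{VS}.) Let $(\wedge Z,\partial)$ be the minimal model of $M$. Then $\Lm$ has the model $\mathcal B_0=(\wedge(Z\oplus\bar Z),D)$, where $|\bar z|=|z|-1$, $Dz=\partial z$ and $D\bar z=-S(\partial z)$. Here $S$ is the derivation with $Sz=\bar z$ and $S\bar z=0$. If $H^*(M;\Q)$ is not generated by one element, $Z$ has at least two generators of odd degree.
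\smallskip

The next lemma is a quantitative form of the argument in \cite{VS}.

\st{Lemma 6.1.} {\it Under the hypotheses of Theorem 1.2 there are $s,h\in\N$ and integers $e_1,\dots,e_h\ge0$ such that
$$\sum_{i=1}^hb_{ks-e_i}(\Lm)\ge k+1\qquad\mbox{for all }k\in\N.$$}

\noindent{\bf Proof.} Order the generators of $Z$ by degree. Let $y_1,y_2$ be the first two odd generators, and let $x_1,\dots,x_r$ be the even generators preceding $y_2$. By minimality and parity, $\partial x_j$ lies in the ideal $(x_1,\dots,x_{j-1})$. For the same reasons, $\partial y_1$ and $\partial y_2$ are polynomials in the $x_j$ without constant or linear terms.

So $\mathcal B_j=\mathcal B_0/(x_1,\dots,x_j)$ is a differential algebra, and $x_j$ is a cocycle in $\mathcal B_{j-1}$ which is not a zero divisor. Multiplication by $x_j$ gives a short exact sequence with quotient $\mathcal B_j$, whence
$$b_d(\mathcal B_j)\le b_d(\mathcal B_{j-1})+b_{d+1-|x_j|}(\mathcal B_{j-1}).$$
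By induction, $b_d(\mathcal B_r)\le\sum_{i=1}^hb_{d-e_i}(\Lm)$ with $h=2^r$ and fixed $e_i\ge0$.

In $\mathcal B_r$ the elements $\bar y_1,\bar y_2$ are cocycles of positive even degree. The image of $D$ lies in the ideal generated by $Z$. Hence the monomials $\bar y_1^a\bar y_2^b$ are linearly independent in the cohomology of $\mathcal B_r$. For $s=|\bar y_1||\bar y_2|$, at least $k+1$ of them have degree $ks$. \hb

\noindent{\bf Proof of Theorem 1.2.} Suppose that $\mathcal Z(M,g)<+\infty$. Choose $J$ with
\begin{equation}\label{tail}
18\,ncs\sum_{j>J}\frac1{\lm_j}<\frac1h .
\end{equation}

Let $K\in\N$ be large. By Lemma 6.1, for each integer $k\in[K,2K]$ one of the degrees $ks-e_i$ has Betti number at least $K/h$. A given degree arises from at most $h$ values of $k$. So there are at least $K/h$ degrees $d$ with
\begin{equation}\label{big}
Ks-\max_ie_i\le d\le2Ks,\qquad b_d(\Lm)\ge K/h .
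\end{equation}

At most $2csK\sum_{j>J}1/\lm_j$ iterates $c_j^m$ with $j>J$ have length at most $2csK$. By Proposition 2.1, each of them, together with its reverse, has local cohomology in at most $9n$ degrees. By (\ref{tail}), some degree $d$ satisfying (\ref{big}) occurs for none of them. For large $K$ we have $d>4n$.

Choose a regular $t\ge2csK$ such that $(2csK,t]$ contains no critical length. By (a), $b_d(\Lm)\le b_d(\Lm^t)$. By (\ref{level}), only the geodesics $c_1,\dots,c_J$ and their reverses contribute to $b_d(\Lm^t)$. Those with $\alpha_j=0$ contribute nothing, since $d>4n$. Proposition 2.1 now gives
$$\frac Kh\le b_d(\Lm)\le\sum_{j\le J,\ \alpha_j>0}2\beta_j\Big(\frac{8n}{\alpha_j}+1\Big).$$
The right side does not depend on $K$, a contradiction. \hb

\noindent{\bf Proof of Corollary 1.1.} Let $(\tilde M,\tilde g)$ be the universal cover. Projection maps $\mathcal C(\tilde M,\tilde g)$ to $\mathcal C(M,g)$, preserves $\lm$, and has fibers with at most $|\pi_1(M)|$ elements. So it suffices to show that $\mathcal Z(\tilde M,\tilde g)=+\infty$.

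If $H^*(\tilde M;\Q)$ is not generated by one element, this is Theorem 1.2. Otherwise the generator has degree $2$. Then $\chi(\tilde M)>0$, and $\pi_2(\tilde M)=H_2(\tilde M;\Z)$ maps onto $\Z$, hence onto $\{\pm1\}$. So Theorem 1.1 applies. \hb

\noindent{\bf Proof of Corollary 1.2.} If the upper limit were finite, we would have $N(L)=O(L/(\log L)^{1+\varepsilon})$. Since $N$ vanishes near $0$, this would give
$$\mathcal Z(M,g)=\int_0^{+\infty}\frac{N(L)}{L^2}\,dL<+\infty,$$
contrary to Theorem 1.1 or Corollary 1.1. \hb

\end{document}
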